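# Non-uniqueness of smooth motions of an incompressible liquid with free surface boundary

Claude

*Autonomous unpublished manuscript*

**Abstract.** For Euler's equations with a free surface and no surface tension, smooth data satisfying the Taylor sign condition determine a unique smooth solution for a short time. We prove that this solution can later branch. We construct $C^\infty$ data for a planar drop, satisfying the sign condition, which have uncountably many $C^\infty$ solutions. No force acts, the vorticity is constant, and the boundary stays smooth and embedded.

## 1. Introduction

A body of ideal incompressible liquid in vacuum, occupying a domain $\mathcal D_t$ at time $t$, has velocity $v$ and pressure $p$ satisfying
$$\partial_tv+v\cdot\nabla v+\nabla p=0,\qquad \operatorname{div}v=0\quad\text{in }\mathcal D_t,\tag{1.1}$$
$$p=0\ \text{ on }\partial\mathcal D_t,\qquad \partial\mathcal D_t\text{ moves with velocity }v.\tag{1.2}$$
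The data are $\mathcal D_0$ and $v_0$. With $\mathcal N$ the exterior normal, the *physical condition*, or Taylor sign condition, is
$$a=-\nabla_{\mathcal N}\,p\ge c_0>0\quad\text{on }\partial\mathcal D_t.\tag{1.3}$$

Wu [W1, W2] proved local well-posedness for irrotational water waves, where (1.3) is automatic. For general vorticity, Christodoulou and Lindblad [CL] proved a priori estimates under (1.3), and Lindblad [L] proved local existence. Other proofs are in [CS, SZ, ZZ]. Ifrim, Pineau, Tataru and Taylor [IPTT] obtained a sharp theory, including uniqueness at essentially Lipschitz regularity of the velocity, again under (1.3).

The condition can be lost during the evolution, as Su [Su] showed in the presence of point vortices. Ebin [E] showed that without it the dependence on the data can be discontinuous; see also [Hao]. On the other hand, solutions in the analytic class exist and are unique with no sign condition [KTV].

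These results do not say whether a smooth motion is determined by its initial state. In a fixed container it always is, by an elementary energy estimate. With a free surface it is not.

**Theorem 1.1.** *There are times $0<t_*<T_*$ and $C^\infty$ data $(\mathcal D_0,v_0)$ satisfying (1.3), with $\mathcal D_0\subset\mathbb R^2$ diffeomorphic to a disc and $\operatorname{curl}v_0=2$, for which (1.1)–(1.2) has a family of solutions $(\mathcal D^\vartheta,v^\vartheta,p^\vartheta)$, $\vartheta\in[-1,1]$, on $[0,T_*]$ with the following properties.*

*(a) Each solution is $C^\infty$ in $(t,x)$ up to the boundary, has embedded boundary, and satisfies (1.3) at $t=0$ and at $t=T_*$.*

*(b) All the solutions coincide for $t\le t_*$.*

*(c) If $\vartheta\ne\vartheta'$, then $\mathcal D_t^\vartheta\neq\mathcal D_t^{\vartheta'}$ along a sequence of times decreasing to $t_*$.*

Thus (1.3) cannot be dropped from the uniqueness theorem, even for $C^\infty$ solutions, and it is not enough to assume it initially. In our example $a$ is negative on part of the boundary near the time $t_*$. Constant gravity can be included by passing to a falling frame. The theorem is two-dimensional; we do not treat bounded bodies in $\mathbb R^3$.

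We know of no earlier example of two smooth solutions of (1.1)–(1.2) with the same data. Non-uniqueness for the planar Euler equations without boundary [V, Ch, Co] uses unbounded vorticity. For the Navier–Stokes equations, Coiculescu and Palasek [CP] and Cheskidov, Dai and Palasek [CDP] obtained non-uniqueness from a cascade that starts at infinite frequency, with solutions that are unbounded at the branching time. We borrow the idea of such a cascade, but here every derivative stays bounded. Non-uniqueness in $C^\infty$ is known for specially constructed linear weakly hyperbolic equations [CJS] and nonlinear analytic systems [M]. In our problem no coefficient can be chosen, and only the data are free.

We now describe the proof. A short wave of frequency $m$ on the surface obeys approximately $\eta_{tt}+mA\eta=0$, where $A$ is a positive multiple of $a$. We start from a solution for which $A$ has a saddle, with critical value zero, at two antipodal particles at time $t_*$. Nearby particles are then unstable only during short time intervals.

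At a sequence of such particles, alternately near the two saddles, we place wave packets of frequencies $m_n\to\infty$. Each is tuned so that it *decays* during its unstable interval. We call it a *switch*, because a very small change of $A$ early in that interval makes it grow instead. A packet that has grown changes $A$ on the opposite side of the drop by an amount quadratic in its amplitude. This is the effect by which Longuet-Higgins [LH] explained microseisms.

So switch $n+1$ can trigger switch $n$, and the normalized amplitudes satisfy $\hat\kappa_n=\hat\kappa_{n+1}^2$. There is no first switch, and this recursion has the solutions $\hat\kappa_n=\exp(2^{-n}\vartheta)$. The actual amplitudes decay faster than any power of $m_n$.

There are two main difficulties. First, we must solve the equations through an unstable region, with data that are not analytic and with the exact growth rate. We do this on complex contours of variable width, an idea used for the Muskat problem in [CCFG], and with a Newton iteration in the spirit of [Ha, L]. Second, we need a lower bound for the triggering. It comes from an explicit leading term with a sign. Successive amplification of separated scales is also the basis of the blow-up construction in [CM].

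In section 2 we reformulate the problem. Sections 3 and 4 contain the linear estimate and the iteration. In sections 5 and 6 we construct a reference solution and fix the parameters. Sections 7 and 8 introduce the packets and the switches. In sections 9 and 10 we compute how one switch triggers the next, and in section 11 we pass to the limit.

## 2. Conformal and Lagrangian coordinates and the linearized operator

Identify $\mathbb R^2$ with $\mathbb C$. A divergence free field with curl $2$ has the form
$$v(t,e^{it}z)=e^{it}\big(\overline{F(t,z)}+iz\big),$$
with $F=\Phi'$ holomorphic in $e^{-it}\mathcal D_t$. In this rotating frame particles move by $z_t=\bar F$, and (1.1) is equivalent to
$$p=-\operatorname{Re}(\Phi_t-2i\Phi)-\tfrac12|F|^2+\tfrac12|z|^2.\tag{2.1}$$
A counterclockwise Lagrangian parametrization $z(t,\alpha)$ of the boundary satisfies
$$z_{tt}+2iz_t-z=-iAz_\alpha,\qquad A=a/|z_\alpha|.\tag{2.2}$$

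We also use conformal coordinates, as in [W1, D, IT]. Let $\lambda\in\mathbb C/2\pi\mathbb Z$ and $\theta=\operatorname{Re}\lambda$. Let $Z(t,\lambda)$ map $\{\operatorname{Im}\lambda>0\}\cup\{i\infty\}$ conformally onto the rotated domain, with $Z=ce^{i\lambda}+O(e^{2i\lambda})$ and $c>0$. Put $V=F\circ Z$ and $X=(Z,V)$.

Write $f^*(\lambda)=\overline{f(\bar\lambda)}$. Let $P$ be the projection onto positive frequencies, and let $\Pi$ be $P$ plus half the mean. The boundary conditions (1.2) prescribe the imaginary part of $Z_t/Z_\lambda$ and the real part of $\Phi_t-2i\Phi$ on the real axis. Hence
$$Z_t/Z_\lambda=\Pi(V^*/Z_\lambda-V/Z_\lambda^*),\qquad (\Phi_t-2i\Phi)\circ Z=-\Pi(VV^*-ZZ^*),$$
the second up to an imaginary constant. Differentiating the second identity, we find that (1.1)–(1.2) is equivalent to
$$Z_t=V^*-uZ_\lambda,\qquad V_t=-uV_\lambda+i\mathbf aZ_\lambda^*+Z^*+2iV,\tag{2.3}$$
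where $u$ and $\mathbf a$, which are real on the real axis, are given by
$$u=\frac{V^*}{Z_\lambda}-\Pi\Big(\frac{V^*}{Z_\lambda}-\frac V{Z_\lambda^*}\Big),\qquad i\mathbf aZ_\lambda Z_\lambda^*=V^*V_\lambda-Z^*Z_\lambda-\partial_\lambda\Pi(VV^*-ZZ^*).$$
We write (2.3) as $\mathcal E(X)=X_t-\mathcal F(X)=0$. The Lagrangian *labels* solve $\theta_t=u(t,\theta)$, and then $z=Z(t,\theta(t,\alpha))$ and $A=\mathbf a/\theta_\alpha$. These formulas define labels and $A$ for any path $X(t)$, whether or not it is a solution.

After a shift of time, Theorem 1.1 is the following statement.

**Theorem 2.1.** *There are $T>0$ and solutions $X^\vartheta$, $|\vartheta|\le1$, of (2.3) on $[-T,T]$, smooth up to the boundary, with $Z^\vartheta$ an embedding of the closed disc and $A>0$ at $t=\pm T$. They coincide for $t\le0$. For $\vartheta\neq\vartheta'$, the maps $Z^\vartheta$ and $Z^{\vartheta'}$ differ along a sequence of times decreasing to $0$.*

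For a variation $\xi=(\dot Z,\dot V)$ of $X$, define $\mathcal T_X\xi=(\tilde\eta,g)$ by
$$2i\tilde\eta=\dot Z^*Z_\lambda-\dot ZZ_\lambda^*,\qquad 2g_\lambda=Z_\lambda\dot V-V_\lambda\dot Z,\qquad g(i\infty)=0.\tag{2.4}$$
This map is invertible, with $\dot Z=-2iZ_\lambda\Pi(\tilde\eta/(Z_\lambda Z_\lambda^*))$. If $w$ is the corresponding variation of $z$, then $\eta=\theta_\alpha\tilde\eta=\operatorname{Im}(\bar wz_\alpha)$ measures the normal displacement. Up to a constant, $2g$ is the variation of $\Phi$. The next lemma is a form of the linearization in [BHL].

**Lemma 2.2.** *If $X$ is a solution, then $\mathcal E'(X)\xi=0$ is equivalent to*
$$\tilde\eta_t+(u\tilde\eta)_\lambda+i(g-g^*)_\lambda=0,\qquad \partial_\lambda\big[(\partial_t+u\partial_\lambda)(g+g^*)-2i(g-g^*)+\mathbf a\tilde\eta\big]=0.\tag{2.5}$$
*In Lagrangian coordinates this reads*
$$\eta_t=\partial_\alpha\operatorname{Im}2g,\qquad\partial_\alpha\big(\operatorname{Re}2g_t+2\operatorname{Im}2g+A\eta\big)=0.\tag{2.6}$$

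*Proof.* We have $\bar w_t=\dot F+F'w$ and $z_{t\alpha}=\overline{F'z_\alpha}$. Therefore $\eta_t=\operatorname{Im}(\dot Fz_\alpha)$, which is the first equation. Since $p$ vanishes on the moving boundary, its Eulerian variation there is $A\eta$. Varying (2.1) gives the second equation. The converse holds because $\mathcal T_X$ is invertible. ∎

Write (2.5) as $(\partial_t-L_X)(\tilde\eta,g)=0$. For an arbitrary path define the *modified linearized operator* $\mathcal L_X=\mathcal T_X^{-1}(\partial_t-L_X)\mathcal T_X$. The proof above uses the equation only to replace $X_t$ by $\mathcal F(X)$ at a given instant. Hence
$$\mathcal L_X\xi=\mathcal E'(X)\xi+\mathcal T_X^{-1}\big(\mathcal T_X'\,\mathcal E(X)\big)\xi.\tag{2.7}$$

## 3. The energy estimate for the modified linearized operator

Let $\tilde X$ be a path on $[t_1,t_2]\subset[0,T]$, with labels $\theta(t,\alpha)$. Given $h(t,\alpha)\ge0$ and a *floor* $0<\varepsilon<1/2$, set
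$$h^\varepsilon(t,\theta)=\theta_\alpha h+\varepsilon e^{C_1(T-t)},\qquad D^\varepsilon(t)=\{\operatorname{Im}\lambda>-h^\varepsilon\}.$$
Let $\|\cdot\|_\varepsilon$ be the supremum norm on $D^\varepsilon(t)$. Fix $0<\delta<1$.

**Definition 3.1.** Let $\varphi(t,\alpha)\ge0$, let $\Lambda(t)>0$ be continuous, and put $\mathfrak a=A+2\varphi+\varepsilon^2$. We call $(\tilde X,\varphi,\Lambda,h,\varepsilon)$ *admissible* if
$$-h_t\ge(1+\delta)\frac{\varphi}{4\Lambda}+C_1h,\qquad|\partial_\theta h^\varepsilon|^2\le\frac\delta4,\tag{3.1}$$
$$\mathfrak a\ge\varphi+c(t+\varepsilon)^2,\qquad|\nabla_{t,\alpha}\mathfrak a|+h\le C\sqrt{\mathfrak a},\tag{3.2}$$
and the following bounds hold:

- $\tilde X$ is holomorphic on $D^\varepsilon$ with ten bounded derivatives, and $e^{i\lambda}/Z_\lambda$ is bounded there.
- $\theta$ and its inverse are bounded in $C^6$.
- $\varphi,h,h_t,h_\alpha$ are bounded in $W^{2,\infty}_\alpha$.

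Here $C_1$ is a sufficiently large constant depending only on the bounds for $\tilde X$.

Constants in this section and the next depend on $\delta$, $T$ and these bounds, but not on $\varepsilon$ or $\Lambda$. The maps $\mathcal F$ and $\mathcal T^{\pm1}$ are built from products, quotients, derivatives, reflection and Cauchy integrals. So they and their first three derivatives with respect to $X$ are bounded from floor $\varepsilon'$ to floor $\varepsilon''<\varepsilon'$ by $(\varepsilon'-\varepsilon'')^{-C}$.

Let $L(t)\ge0$ be any function with $-L'\ge\Lambda$.

**Proposition 3.2.** *Assume admissibility, and let $\varepsilon/2\le\varepsilon''<\varepsilon'\le\varepsilon$. Suppose that $X-\tilde X$ and its first ten derivatives are at most $\varepsilon$ on $D^{\varepsilon'}$. Then $\mathcal L_X\xi=\mathsf F$, $\xi(t_1)=\xi_0$ has a solution with*
$$e^{L(t)}\|\xi(t)\|_{\varepsilon''}\le(\varepsilon'-\varepsilon'')^{-C}\Big(e^{L(t_1)}\|\xi_0\|_{\varepsilon'}+\sup_te^{L}\|\mathsf F\|_{\varepsilon'}\Big).$$

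*Proof.* We solve (2.5) with a source. The mean of $\tilde\eta$ is found by integration in time and can be moved into the source. So we may write $\tilde\eta=\chi_\lambda$. In this proof $h$, $\varphi$, $\mathfrak a$ stand for $h^{\varepsilon'''}$, $\theta_\alpha\varphi$, $\theta_\alpha\mathfrak a$ as functions of $(t,\theta)$, with $\varepsilon''<\varepsilon'''<\varepsilon'$.

On the curve $\mathcal C=\{\theta-ih\}$ define real functions $\tilde u,\sigma$ by
$$\frac{u+ih_t}{1-ih_\theta}=\tilde u-i\sigma.$$
Since $u(\theta-ih)=u(\theta)+O(h)$, (3.1) gives
$$\sigma\ge h,\qquad \sigma_1:=(1-\delta/4)\sigma\ge\varphi/(4\Lambda).\tag{3.3}$$

*Existence.* Because $\sigma>0$, backward characteristics of $\partial_t+u\partial_\lambda$ stay in the strip $|\operatorname{Im}\lambda|<h$, for each value of the floor. Integrate the equations for $\chi$ and $g+g^*$ along them, and iterate in Hölder norms on the strips. The Hilbert transform is bounded in these norms. The only loss of a derivative comes from $\mathbf a\chi_\lambda$, and it occurs at most once in two time integrations. If the floor is reduced by $d$ in total, the $j$-th term is bounded by $C^j(j/d)^{(j+1)/2}/j!$. The series therefore converges on all of $[t_1,t_2]$.

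*The equations on the contour.* Put $\Xi=P\chi$, $\varrho=\Xi_\lambda$ and $D=-i\partial_\theta$, with all functions restricted to $\mathcal C$. If $f$ is holomorphic in the domain, $f(i\infty)=0$, and $c=c(\theta)$, then Green's formula gives, for holomorphic $f_1$,
$$\oint\overline{cf_1}\,Df\,d\theta=2\iint\big(c\,\overline{f_{1,\lambda}}+\tfrac12c_\theta\bar f_1\big)f_\lambda.\tag{3.4}$$
In particular $\langle f\rangle^2:=\oint\bar fDf=2\iint|f_\lambda|^2$. This quantity controls the $L^2$ norms of $f$ and $f^*$ on $\mathcal C$.

Apply $P$ to (2.5). The commutators of $P$ with $u$ and $\mathbf a$ have divided differences of these functions as kernels, and so are smoothing. With $\mathsf D=\partial_t+\tilde u\partial_\theta+\sigma D$ we obtain
$$\mathsf D\Xi=-ig+S_1,\qquad \mathsf Dg=2ig-\mathbf a\varrho+S_2,\qquad \mathsf D\varrho=\frac{Dg}{1-ih_\theta}-u_\lambda\varrho+\partial_\lambda S_1.$$
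Here $\|S_j\|_{C^1}\le C(\langle\Xi\rangle+\langle g\rangle)+\mathsf s$, where $\mathsf s=(\varepsilon'-\varepsilon''')^{-C}\|\mathsf F\|_{\varepsilon'}$ bounds the source.

*The energy.* Let $E=\oint\mathfrak a|\varrho|^2+\langle g\rangle^2+\langle\Xi\rangle^2$. By (3.2),
$$E'\le-2\oint\sigma|Dg|^2-2\operatorname{Re}\oint\sigma\mathfrak a\bar\varrho D\varrho+2\operatorname{Re}\oint(2\varphi+e)\varrho\overline{Dg}+\frac{CE}{t+\varepsilon}+C\mathsf s\sqrt E,\tag{3.5}$$
where
$$e=\frac{\mathfrak a}{1+ih_\theta}-\mathbf a-2\varphi=O(h+\mathfrak a|h_\theta|).$$
Since $h\ge0$ has a bounded second derivative, $h_\theta^2\le Ch$. Hence $|e|^2/\sigma\le C\sqrt{\mathfrak a}$, and the term with $e$ is at most $\frac\delta2\oint\sigma|Dg|^2+CE/(t+\varepsilon)$.

By (3.4) with $c=\sigma\mathfrak a$,
$$2\operatorname{Re}\oint c\bar\varrho D\varrho=4\iint c|\varrho_\lambda|^2+\iint c_\theta\,\partial_\theta|\varrho|^2.$$
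We have $|c_{\theta\theta}|\le C$ and $|c_\theta|\le C\sqrt{\mathfrak a}$. An integration by parts shows that the last integral is $O(E/(t+\varepsilon))$.

We split the remaining term $4\operatorname{Re}\oint\varphi\varrho\overline{Dg}$ into equal halves. For the first half, (3.3) and $\varphi\le\mathfrak a$ give
$$2\varphi|\varrho||Dg|\le2\sigma_1|Dg|^2+2\Lambda\mathfrak a|\varrho|^2.$$
For the second half, (3.4) gives
$$2\operatorname{Re}\oint\varphi\varrho\overline{Dg}\le4\iint\varphi|\varrho_\lambda||g_\lambda|+CE\le4\iint\sigma\mathfrak a|\varrho_\lambda|^2+2\Lambda\langle g\rangle^2+CE.$$
Altogether,
$$E'\le\Big(2\Lambda+\frac C{t+\varepsilon}\Big)E+C\mathsf s\sqrt E.$$
Gronwall's lemma loses only a factor $\varepsilon^{-C}$, and Cauchy's estimates complete the proof. ∎

## 4. The Newton iteration

**Proposition 4.1.** *Assume admissibility. There is $C_2$ such that, if*
$$e_0:=e^{L(t_1)}\|X_{\rm in}-\tilde X(t_1)\|_\varepsilon+\sup_te^L\|\mathcal E(\tilde X)\|_\varepsilon\le\varepsilon^{2C_2},$$
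*then (2.3) has a solution on $[t_1,t_2]$ with $X(t_1)=X_{\rm in}$ and*
$$e^L\|X-\tilde X\|_{\varepsilon/2}\le\varepsilon^{-C_2}e_0.$$
*The same holds with time reversed.*

*Proof.* Put $X_0=\tilde X$ and $X_{j+1}=X_j+\xi_j$, where $\mathcal L_{X_j}\xi_j=-\mathcal E(X_j)$. The data are $\xi_0(t_1)=X_{\rm in}-\tilde X(t_1)$, and $\xi_j(t_1)=0$ for $j\ge1$.

For $j\ge1$ let $e_j$ be the supremum of $e^L\|\mathcal E(X_j)\|$ at floor $(1+2^{-j})\varepsilon/2$. Proposition 3.2 gives $e^L\|\xi_j\|\le(2^j/\varepsilon)^Ce_j$ at an intermediate floor. By (2.7), $\mathcal E(X_{j+1})$ is quadratic in $\xi_j$ and $\mathcal E(X_j)$. Since $L\ge0$, we get
$$e_{j+1}\le(2^j/\varepsilon)^{C}e_j^2.$$
For $C_2$ large this converges quadratically. By Cauchy's estimates every $X_j$ satisfies the hypothesis of Proposition 3.2. ∎

## 5. The reference solution

Throughout, $\alpha_*$ denotes $0$ or $\pi$. For a solution labelled by $\alpha=\theta$ at $t=0$, let $J\in\mathbb R^6$ be the values of $(A,A_t,A_\alpha)$ at the two points $(0,\alpha_*)$. By (2.3), $J$ is a smooth function of $X(0)$.

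**Lemma 5.1.** *There are $T>0$ and a real analytic solution $X^0$ on $[-T,T]$, with embedded boundary, whose coefficient $A^0$ has the following properties.*

*(i) $A^0(\pm T,\cdot)>0$, and $A^0(t,\alpha_*)>0$ for $0<|t|\le T$.*

*(ii) With $x=\alpha-\alpha_*$, and constants $c>0$ and $0<\beta'<\beta/10$ that may depend on $\alpha_*$,*
$$A^0=c(t-\beta x)(t+\beta'x)+O(|t|^3+|x|^3).$$

*(iii) The differential of $J$ at $X^0(0)$ is invertible on a six-dimensional space of analytic variations.*

*Proof.* We perturb the shear flow $v=(-2x_2,0)$, $p=0$, which fills the unit disc at $t=0$ and has $F(0,z)=iz$. In the fixed frame its boundary is $\mathbf x=e^{i\alpha}-2t\sin\alpha$, and $A=0$. We vary only $F(0,\cdot)$, in two ways.

The first variation is $\dot F=iz/2$. It is tangent to affine motions $\mathbf x=\mathbf M(t)e^{i\alpha}$, for which $\mathbf M''=A\mathbf M^{-T}$ with $A=A(t)$. Differentiating $\det\mathbf M=1$ twice gives $A|\mathbf M|^2=-2\det\mathbf M'$. One more differentiation shows that $A|\mathbf M|^4$ is constant. For the shear $|\mathbf M|^2=2+4t^2$, so
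$$\dot A=(1+2t^2)^{-2}.$$

The second variation has $2g_\alpha=K_0$ at $t=0$, where $K_0$ is holomorphic and $K_0(i\infty)=0$. Since $A=0$, the second equation in (2.6) is closed. The operator taking $\operatorname{Re}g$ to $\operatorname{Im}g$ is the Hilbert transform in $\alpha$ plus a smoothing operator. Hence
$$K:=2g_\alpha=e^{2it}K_0+O(\|K_0\|_{L^1})$$
in every $C^j$ norm. The variation $\mathbf w$ of $\mathbf x$ satisfies
$$\bar{\mathbf w}_t=K/\mathbf x_\alpha+i\mathbf w-i\bar{\mathbf w},\qquad\bar{\mathbf w}_{tt}=i\dot A\bar{\mathbf x}_\alpha.$$
Differentiate the first identity and use $\mathbf x_{\alpha t}=i(\mathbf x_\alpha-\bar{\mathbf x}_\alpha)$. This gives
$$\dot A=2\operatorname{Re}\big(e^{2it}K_0/\mathbf x_\alpha^2\big)+O(\|K_0\|_{L^1}).$$
At $\alpha_*$ we have $\mathbf x_\alpha^2=-(1+2it)^2$. Put
$$\mathbf c(t)=e^{2it}(1+2t^2)^2(1+2it)^{-2}=e^{-2it}+O(t^3),$$
and fix $T$ such that $\operatorname{Re}\mathbf c(t)<1$ for $0<|t|\le T$.

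The convex open set $\{\zeta:1+\operatorname{Re}(\mathbf c(\pm T)\zeta)>0\}$ contains $[-1,0]$. In it choose an analytic Jordan curve through $0$ and $-1$. We require that near $-1$ it has the form
$$\operatorname{Re}\zeta+1=-\iota(\operatorname{Im}\zeta)^2+O(|\operatorname{Im}\zeta|^3),$$
with $\iota>0$ small and the interior on the right. Let $r$ map the upper half-plane conformally onto the interior, with $r(0)=-1$ and $r(\infty)=0$. Then $r'(0)=-i\mu$ with $\mu>0$. For real $y$,
$$1+\operatorname{Re}(\mathbf c(t)r(y))=2t^2-2\mu ty-\iota\mu^2y^2+O(|t|^3+|y|^3).\tag{5.1}$$
This quadratic form is of the type in (ii).

Now take
$$K_0=-\tfrac12\sum_{\alpha_*}\big(r(2R\tan\tfrac{\lambda-\alpha_*}2)-r(2iR)\big)$$
and add the two variations. As $R\to\infty$ we have $\|K_0\|_{L^1}\to0$. In the variables $t$ and $y=R(\alpha-\alpha_*)$, the function $(1+2t^2)^2\dot A$ converges locally in $C^\infty$ to the left side of (5.1). For large $R$, the function $\dot A(\pm T,\cdot)$ is positive on the whole circle. This follows from the choice of the curve and from $r(\infty)=0$.

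At each $\alpha_*$ we may add to $r$ a combination of $(1-iy)^{-1}$ and $(1-iy)^{-2}$. This gives three real parameters that move $\operatorname{Re}r(0)$, $\operatorname{Im}r(0)$ and $\operatorname{Re}r'(0)$ independently. In the limit these numbers determine the three components of $J$.

Fix a large $R$ and multiply the variation by a small $s>0$. Apply Propositions 3.2 and 4.1, with $\varphi=1$ and a large constant $\Lambda$, to the shear flow plus $s$ times the linearized solution. We get a solution on $[-T,T]$ with $A=s\dot A+O(s^2)$ in $C^3$. By the implicit function theorem the six parameters can be chosen so that $J=0$, with invertible differential. Then (i)–(iii) hold. ∎

## 6. The parameters and the contours

We choose, in this order, a large absolute constant $M$, a small $\delta$, a large $\Lambda_0$, a large $N_1$ and a large $m_1$. Put
$$m_{n+1}=m_n^M,\qquad\ell_n=\log m_n,\qquad\varepsilon_n=m_n^{-10},\qquad W_n=m_n^{-N_n},$$
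and let $m_0=m_1^{1/M}$. The integers $N_n$ satisfy $N_{n+1}-N_n\in\{0,1\}$ and $N_n\to\infty$. Step $n$ below will require only that $m_n$ exceed a threshold depending on $N_n$. We let $N_n$ grow so slowly that this always holds. The target amplitudes are
$$\kappa_n=-W_n\exp(2^{-n}\vartheta),\qquad\text{so that}\quad\kappa_n=-W_n(\kappa_{n+1}/W_{n+1})^2.\tag{6.1}$$

Let $\alpha_n=\alpha_*+x_n$, with $\alpha_*=0$ for even $n$ and $\alpha_*=\pi$ for odd $n$. Here $x_n>0$ is defined by
$$\sqrt{m_n}\int_0^{\beta x_n}\sqrt{c(\beta x_n-t)(t+\beta'x_n)}\,dt=20MN_n\ell_n.$$
Set $T_n=2\beta x_n$, which is at most $\ell_nm_n^{-1/4}$, and set $T_0=T_1$.

Let $\rho^2=t^2+\sin^2\alpha$. Choose a smooth $\psi$ with $(2\delta-y)_+\le\psi(y)\le(3\delta-y)_+$, and put
$$\varphi=\rho^2\psi(A^0/\rho^2),\qquad\gamma_n(t)=\sqrt{m_n\varphi(t,\alpha_n)},\qquad\Gamma_n(t)=\int_t^T\gamma_n.$$
By Lemma 5.1, for small $\delta$ the function $\varphi$ vanishes in a wedge $|\alpha-\alpha_*|\le c|t|$. Also $\gamma_n=0$ for $|t|\ge T_n$.

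For a finite set $S$ of indices let $\Lambda_S=\Lambda_0+\frac12\sum_{j\in S}\gamma_j$, and define $h_S$ on $[0,T]$ by
$$-\partial_th_S=(1+\delta)\frac\varphi{4\Lambda_S}+C_1h_S,\qquad h_S(T)=0.\tag{6.2}$$
Write $h_n=h_{\{1,\dots,n\}}$. Enlarging $S$ decreases $h_S$. We make the same definitions on $[-T,0]$ with time reversed.

**Lemma 6.1.** *(i) Suppose that $\tilde X$ and its labels are close to those of $X^0$ in the norms of Definition 3.1, and that*
$$|A-A^0|\le\delta\rho^2+\varepsilon^2/2,\qquad|\nabla(A-A^0)|\le\rho+\varepsilon.\tag{6.3}$$
*Then $(\tilde X,\varphi,\Lambda_S,h_S,\varepsilon)$ is admissible, with constants independent of $S$.*

*(ii) If $n\in S$ and $|\alpha-\alpha_n|\le3\ell_n/\sqrt{m_n}$, then*
$$m_nh_S(t,\alpha)\le\tfrac12(1+2\delta)\Gamma_n(t)+1.$$

*Proof.* We have $\varphi\ge2\delta\rho^2-A^0$, so $\mathfrak a\ge\varphi+\delta\rho^2+\varepsilon^2/2$. Next, $|\nabla^j\varphi|\le C\rho^{2-j}$, and $\varphi(\cdot,\alpha)$ is supported in $|t|\le C|\sin\alpha|$. Thus $h_S$ is bounded in $W^{3,\infty}_\alpha$ by $C/\Lambda_0$ and vanishes at $\alpha_*$. This proves (i).

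For (ii) use $\Lambda_S\ge\gamma_n/2$ and $|\varphi_\alpha|\le C\sqrt\varphi$. At $\alpha_n$ these give
$$m_nh_S\le\tfrac12e^{C_1T_n}(1+\delta)\Gamma_n,\qquad|\partial_\alpha h_S|\le CT_nm_n^{-1/2}.$$
Near $\alpha_n$ we also have $|\partial_\alpha^2h_S|\le CT_n$. Taylor's formula gives (ii). ∎

**Conventions for step $n$.** We drop the index $n$ from $m,\ell,N,W$. A prime on $m,W,\kappa,\Gamma$ indicates the index $n+1$.

A quantity is *negligible* if it is $O(m^{-j})$ for every $j$.

We write $\preceq$ for an inequality up to a factor $m^{C(\sqrt\delta M^2N+MC_2)}$, where $C$ depends only on $X^0$. Only finitely many such $C$ occur. We choose $\delta$ and $N_1$ so that all these factors are at most $m^{N/100}$. The losses in Propositions 3.2 and 4.1 are of this form.

Floors are fixed multiples of $\varepsilon_n$ or $\varepsilon_{n+1}$. We begin with a large multiple and halve it a bounded number of times, without indicating this. Paths that we compare will differ by much less than the floor. It is then immaterial whose labels define the domain.

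Since $\gamma_jT_n\ll1$ for $j<n$, on $[0,T_n]$ those indices contribute only $O(1)$ to $\int\Lambda_S$.

We will construct solutions $U_0=X^0,U_1,U_2,\dots$ on $[-T,T]$, labelled by $\alpha=\theta$ at $t=0$, such that
$$J(U_n(0))=0,\qquad\|U_n-U_{n-1}\|\le m_n^{-4MN_n}\quad\text{for the contour }h_n\text{ and floor }2\varepsilon_n.\tag{6.4}$$
By Cauchy's estimates the coefficients $A$ of all the $U_n$ are then as close to $A^0$ in $C^2$ as we wish. Since $J=0$, they satisfy (6.3) with $\varepsilon=0$. A perturbation of $U_{n-1}$ of size $\preceq m^{-N}$ is far smaller than $\varepsilon_{n+1}^{20}$, so Lemma 6.1 applies to it as well.

## 7. The wave packets

In this section $A$ is the coefficient of $U_{n-1}$ or of $U_{n-2}$, and $0\le t\le T_{n-1}$. Let $\Delta_r$ be the complex disc $|\alpha-\alpha_n|\le r\ell/\sqrt m$. These discs are much smaller than the floor $\varepsilon_{n-1}$.

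The system (2.6) is satisfied locally by $\eta=\eta_++\eta_+^*$ and $g_\alpha=i\partial_t\eta_+$, provided that
$$\partial_t^2\eta_+-2i\partial_t\eta_+-i(A\eta_+)_\alpha=0.\tag{7.1}$$
We take
$$\eta_+=f\exp\big(it+im(\alpha-\alpha_n)-\tfrac m2(\alpha-\alpha_n)^2\big).$$
Then (7.1) becomes
$$f_{tt}+f+\mathcal K_Af=0,\qquad\mathcal K_Af=m\big(1+i(\alpha-\alpha_n)\big)Af-i(Af)_\alpha.\tag{7.2}$$
The *frozen equation* is $y''+(1+mA(t,\alpha_n))y=0$.

Put $s=m^{1/4}t$, $Q=m^{-1/2}(1+mA(t,\alpha_n))$ and $\zeta=m^{1/4}\beta x_n$, so that $1\ll\zeta\le\ell$. As a function of $s$, $Q$ is convex with bounded second derivative, and $-Q(0)$ is comparable to $\zeta^2$. It has a single zero, at a time $t_n<T_n$, where its slope is comparable to $\zeta$. For $s\ge2\zeta$ it is comparable to $s^2$. Define
$$G(t)=\int_0^t(1+mA(t',\alpha_n))_-^{1/2}dt',\qquad\bar G=G(t_n),\qquad\omega=(Q^2+1)^{1/4},$$
$$|y|_t=\omega^{1/2}|y|+\omega^{-1/2}m^{-1/4}|y_t|.$$
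By (6.3) and the definition of $\varphi$,
$$\bar G=20MN\ell\,(1+O(\sqrt\delta)),\qquad0\le\Gamma_n(t)-(\bar G-G(t))\le C\sqrt\delta\,\bar G.\tag{7.3}$$
Let $y_\pm$ be the frozen solutions with $y_+'(0)=0$, $y_+(t_n)=1$ and $y_-'(t_n)=0$, $y_-(0)=1$. On $[0,t_n]$ they are positive, convex and monotone.

**Lemma 7.1.** *Every frozen solution satisfies $|y|_t\le\ell^Ce^{|G(t)-G(t')|}|y|_{t'}$. On $[0,t_n]$,*
$$y_+=\ell^{O(1)}e^{G(t)-\bar G},\qquad y_-=\ell^{O(1)}e^{-G(t)},\qquad\mathsf w:=y_+'y_--y_+y_-'=\ell^{O(1)}m^{1/4}e^{-\bar G}.$$

*Proof.* Let $E=\omega|y|^2+|y_s|^2/\omega$. Then
$$|E_s|\le\big(|\omega_s|/\omega+2\sqrt{Q_-}+\omega^{-3}\big)E,$$
which gives the bound for $s\le2\zeta$. For $s\ge2\zeta$ the equivalent quantity $E+\omega_s\omega^{-2}\operatorname{Re}(\bar yy_s)$ has derivative $O(s^{-2}E)$.

For the lower bounds, follow $y_+$ forward from $0$ and $y_-$ backward from $t_n$. In the direction of growth,
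$$(yy_s)_s=y_s^2+Q_-y^2\ge2\sqrt{Q_-}\,yy_s,\qquad0\le y_s\le C\zeta y.$$
After an $s$-interval of length $1/\zeta$, the product $yy_s$ is at least $c/\zeta$ times the initial value of $y^2$. The lower bounds for $y_\pm$ and $|y_-'(0)|$ follow. Finally $\mathsf w=-y_+(0)y_-'(0)$. ∎

**Lemma 7.2.** *Let $|\hat A-A|\le1/m$ on $\Delta_r$, where $2\le r\le20$. Let $f^0$ be holomorphic on $\Delta_r$ and solve the frozen equation with a source. Then (7.2), with coefficient $\hat A$, the same source and the same data at $t_1$, has a solution on $\Delta_{r-1}$. In both time directions,*
$$e^{-|G(t)-G(t_1)|}|f-f^0|_t\le\ell^C\Big|\int_{t_1}^te^{-|G(t')-G(t_1)|}\omega^{1/2}\sup_{\Delta_r}|f^0|\,dt'\Big|.$$

*Proof.* At $\alpha_n$ we have $|A|+|A_\alpha|\le C\rho$. Hence $\mathcal K_{\hat A}-mA(t,\alpha_n)$ has norm at most $C\ell^2(\sqrt m\rho+1)/d$ from $\Delta_{r'}$ to $\Delta_{r'-d}$. Moreover,
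$$m^{-1/4}\omega^{-1}(\sqrt m\rho+1)\le\ell^C.$$
Use Duhamel's formula and Lemma 7.1, with $d=1/j$ in the $j$-th iterate. That iterate is bounded by the right side times $(\ell^CT_{n-1})^{j-1}j^j/(j-1)!$. The series converges because $\ell^CT_{n-1}\ll1$. ∎

We now turn $f$ into a variation of a solution $X$. We assume that $X$ is holomorphic, with the bounds of Definition 3.1, in a complex neighborhood of $\alpha_n$ of radius $c\varepsilon_{n-1}$. On the box
$$|\operatorname{Re}(\alpha-\alpha_n)|\le\ell/\sqrt m,\qquad-\ell^2/(4m)\le\operatorname{Im}\alpha\le\ell^2/m,$$
put
$$\dot Z=-2i\eta_+/z_\alpha^*,\qquad\dot V=2i\partial_t\eta_+/z_\alpha+V_\lambda\dot Z/Z_\lambda.\tag{7.4}$$
Regard these as functions of $\lambda'=\theta(t,\alpha)$. Define $\pi_X[f]$ by integrating them along the bottom side of the box against the kernel
$$\frac1{2\pi}\,\frac{e^{2i(\lambda-\lambda')}}{1-e^{i(\lambda-\lambda')}}.$$
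This variation preserves the normalization of $Z$.

**Lemma 7.3.** *Let $f,f_t$ be polynomially bounded in $m$ on $\Delta_3$. The variation $\pi_X[f]$ is holomorphic off the bottom side. At distance at least $1/m$ from that side it equals (7.4) in the box and $0$ outside, up to negligible errors. On the contour $h_S$ with $n\in S$, again up to negligible errors,*
$$\|\pi_X[f]\|\preceq e^{\Gamma_n/2}\sup(|f|+|f_t|).\tag{7.5}$$
*If $f$ solves (7.2) with the coefficient of $X$, then $\mathcal E'(X)\pi_X[f]$ is negligible on that contour.*

*Proof.* The Gaussian is $O(e^{-\ell^2/5})$ near the other three sides. So the first assertion is Cauchy's formula.

By Lemma 6.1(ii) the contour stays well above the bottom side, since $\Gamma_n=O(MN\ell)\ll\ell^2$. The same lemma gives (7.5).

By (2.4) and (7.4), $\mathcal T_X\pi_X[f]$ agrees on the strip, up to negligible errors, with the local solution described before (7.1). So it satisfies (2.5) with a negligible source. ∎

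**Definition 7.4.** Using the frozen equation of $U_{n-1}$, define $s_n<t_n$ by $\bar G-G(s_n)=40N\ell$. Let $\mathcal Q_n(\vartheta)$ be the set of variations $\pi_{U_{n-1}}[f]$ at time $s_n$ for which $(f,f_t)$ is holomorphic on $\Delta_{10}$ and
$$|f-\kappa_ny_+|_{s_n}\le m^{-1/10}\,|\kappa_n|\,m^{-40N}.$$

For $q\in\mathcal Q_n(\vartheta)$, (7.3) and (7.5) give
$$e^{\Gamma_n(s_n)/2}\|q\|\preceq W.\tag{7.6}$$

## 8. The switches

Assume that $U=U_{n-1}$ has been constructed. Let $y_\pm$ and $\mathsf w$ belong to $(U,m,\alpha_n)$. Let $\tilde y$ be the solution $y_+$ belonging to $(U,m',\alpha_{n+1})$. Put
$$c_*=\frac1{4\sqrt\pi\,|Z_\lambda(0,0)|^2|Z_\lambda(0,\pi)|^2},\qquad\mathfrak c=\frac{c_*m}{\mathsf w\sqrt{m'}}\int_0^{t_n}\tilde y^2\,(y_-^2)''\,dt,\qquad b=\frac W{\mathfrak c\,W'^2},\tag{8.1}$$
where $Z$ belongs to $U$.

The integrand is nonnegative, because
$$(y_-^2)''=2y_-'^2+2(1+mA)_-\,y_-^2.$$
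This expression is at most $\ell^Cm^{1/2}$ on $[0,t_n]$ and at least $\ell^{-C}m^{1/2}$ on $[0,T_{n+1}]$. By Lemma 7.1, the integrals of $\tilde y^2$ over $[0,T_{n+1}]$ and over $[0,T_n]$ are both $\ell^{O(1)}m'^{-1/4}$. Hence
$$\mathfrak c=\ell^{O(1)}m^{5/4}m'^{-3/4}e^{\bar G},\qquad b\preceq m^{-18MN}.\tag{8.2}$$

Let $f_P$ solve (7.2) for $U$ on $[0,T_n]$, with the data of $by_-$ at $t_n$. By Lemma 7.2, on $\Delta_{19}$,
$$|f_P-by_-|_t\le\ell^Cm^{-1/4}\,be^{-G(t)}.\tag{8.3}$$
The $n$-th switch is $\pi_P=\pi_U[f_P]$.

**Proposition 8.1.** *There is a solution $U_n$ satisfying (6.4) such that, on $[0,T_n]$,*
$$U_n=U+\pi_P+e_n,\qquad e^{\Gamma_n/2}\|e_n\|\le m^{-5MN}.\tag{8.4}$$

*Proof.* By Lemma 5.1(iii) there is an analytic correction of size $\preceq b$ which, added to $U(0)+\pi_P(0)$, restores $J=0$. The sum is the datum $U_n(0)$.

On $[0,T_n]$ apply Proposition 4.1 to $\tilde X=U+\pi_P$, with contour $h_n$ and $L=\Gamma_n/2+O(1)$. By (7.3), (7.5) and (8.2), the weighted error is
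$$\preceq b^2e^{3\bar G/2}+be^{\bar G/2}\preceq m^{-6MN}.$$
This gives (8.4). Also $\|\pi_P\|\preceq m^{-8MN}$.

On $[T_n,T]$ apply Proposition 4.1 to $\tilde X=U$. By (7.3) and $\ell_j=M^{j-n}\ell$,
$$\Lambda_0T+\tfrac12\sum_{j<n}\Gamma_j(0)\le11N\ell.\tag{8.5}$$
So the difference grows by a factor $\preceq m^{11N}$.

On $[-T,0]$ apply Proposition 4.1 backward to $\tilde X=U$. Since $\beta'<\beta/10$, we have $\int_{-T}^0\gamma_n\le\bar G/10$, and the analogue of (8.5) holds. The weighted size of the datum is therefore $\preceq be^{\bar G/10}m^{11N}\le m^{-15MN}$. This proves (6.4). ∎

The solutions $U_n$ do not depend on $\vartheta$.

## 9. The far field of a wave packet

Keep $U=U_{n-1}$. Put $t_1=s_{n+1}$ and $I=|\kappa'|^2m'^{-3/4}$. We compute the effect of a growing packet at $\alpha_{n+1}$ on the coefficient $A$ near $\alpha_n$, in the absence of the $n$-th switch.

**Proposition 9.1.** *Let $q\in\mathcal Q_{n+1}(\vartheta)$. There is a solution $Y$ on $[t_1,T_n]$, with $Y(t_1)=U(t_1)+q$ and the labels of $U$ at $t_1$, such that*
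$$\|Y-U\|\preceq W'e^{-\Gamma'/2}.\tag{9.1}$$
*This holds on the contour $h_{n+1}$ and in a complex neighborhood of $\alpha_n$ of radius $c\varepsilon_{n-1}$. Define $\Theta$ by $\Theta_{tt}=A_Y-A_U$ and $\Theta=\Theta_t=0$ at $t_1$. Then*
$$\int_{t_1}^{T_n}\sup_{\Delta_{20}}\big|\Theta-c_*|\kappa'|^2m'^{-1/2}\tilde y^2\big|\,dt\le m^{-1/6}I,\tag{9.2}$$
*where $\Delta_{20}$ is the disc around $\alpha_n$.*

*Proof. Step 1: existence.* Let $S=\{1,\dots,n-1,n+1\}$. Choose a fixed smooth $\psi_0(\alpha)\ge0$, equal to $1$ near $\alpha_n$ and to $0$ near $\alpha_{n+1}$. Solve (6.2) with $\varphi+\psi_0$ in place of $\varphi$, and with value $h_S(T_n)+c\varepsilon_{n-1}\psi_0$ at $T_n$. Since $T_n\ll\varepsilon_{n-1}$, this contour lies within the domain of $U$. It is admissible, with $\varphi+\psi_0$, and $L=\Gamma'/2+O(1)$.

Let $Y_1$ solve $\mathcal E'(U)Y_1=0$ with datum $q$. Let $Y_2$ solve $\mathcal E'(U)Y_2=\mathcal F''(U)(Y_1,Y_1)$ with zero datum. By (7.6) and Proposition 3.2,
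$$e^L\|Y_j\|\preceq W'^j,\qquad j=1,2.$$
Proposition 4.1 gives $Y=U+Y_1+\frac12Y_2+e$ with $e^L\|e\|\preceq W'^3$. This proves (9.1).

By (6.4), $U_n-U$ is far smaller than $m'^{-10}$. Inverting (7.4), we can therefore write $q$, up to a negligible error, as a packet for $U$. Its amplitude satisfies the inequality of Definition 7.4 with $\tilde y$ in place of $y_+$ and an extra factor $2$. We construct $Y_1$ as the packet given by Lemmas 7.2 and 7.3, plus a negligible correction from Proposition 3.2.

Let $\eta_+$ be its density, cut off outside the box. By Lemmas 7.1 and 7.2,
$$\int_{t_1}^{T_n}\Big|\oint|\eta_+|^2d\alpha-\sqrt{\pi/m'}\,|\kappa'|^2\tilde y^2\Big|dt\le\ell^Cm^{-1/4}I,\qquad\int_{t_1}^{T_n}\!\oint|\eta_+|^2\le\ell^CI.\tag{9.3}$$

*Step 2: the first variation.* From now on we omit negligible errors. Let $w,w_2$ and $A_1,A_2$ be the first two $\mu$-derivatives at $\mu=0$ of $z$ and $A$ along the family $U+\mu Y_1+\frac12\mu^2Y_2$. This family solves (2.3) up to $O(\mu^3)$. Let $\operatorname{lin}(\cdots)$ denote a linear combination with coefficients determined by $U$.

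Since $\operatorname{Im}(\bar wz_\alpha)=2\operatorname{Re}\eta_+$, there is a real function $\tau$ with
$$\bar w=2i\eta_+/z_\alpha+\tau\bar z_\alpha.$$
We have $\bar w_t=F'w+\dot F$ and $\dot F=2i\partial_t\eta_+/z_\alpha$. Hence
$$\tau_t=\operatorname{lin}(\eta_+,\bar\eta_+,\tau).\tag{9.4}$$
The variation of (2.2) is $iA_1\bar z_\alpha=\bar w_{tt}-2i\bar w_t-\bar w-iA\bar w_\alpha$. The terms with $\partial_\alpha\eta_+$ cancel by (7.1), leaving
$$A_1=-A\tau_\alpha+\operatorname{lin}(\partial_t\eta_+,\partial_t\bar\eta_+,\eta_+,\bar\eta_+,\tau).\tag{9.5}$$
In particular $w$ and $A_1$ are negligible near $\alpha_n$. By the two-constants theorem this remains true on $\Delta_{20}$.

*Step 3: the quadratic terms.* Put $k=\varepsilon_{n-1}^{-2}=m^{20/M}$ and
$$\|\mathsf f\|_{-j}=\sup\Big\{\Big|\oint\mathsf f\chi\,d\alpha\Big|:\ |\partial^i\chi|\le k^i\text{ for }i\le j\Big\}.$$
Write $\mathsf f\in\mathcal O$ if $\int_{t_1}^{T_n}\|\mathsf f\|_{-j}\,dt\lesssim k^CI$, for some absolute constants $j$ and $C$. Implicit constants may depend on $N$, but the exponents of $k$ in this proof are absolute. We choose $M$ so that all these powers of $k$ are at most $m^{1/20}$.

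Let $\mathcal H$ be the Hilbert transform in $\theta$, written in the variable $\alpha$. Modulo constants it takes the real part of a holomorphic function to its imaginary part. The class $\mathcal O$ is preserved by $\partial_\alpha$, by $\partial_\alpha\mathcal H$ and its time derivative, and by multiplication with coefficients determined by $U$. Integration in time maps $\mathcal O$ into $T_n\mathcal O$. The values at $t_1$ that arise in such integrations are quadratic in $q$. They are smaller than $m'^{-N}I$ and will be ignored.

By (9.3) and (9.4), products of two of $\eta_+,\bar\eta_+,\tau$ lie in $\mathcal O$. If one factor is $\tau$, they lie in $T_n\mathcal O$. For products containing a time derivative we use (7.1), which gives
$$\partial_t\operatorname{Im}(\bar\eta_+\partial_t\eta_+)=\partial_t|\eta_+|^2+A_\alpha|\eta_+|^2+\tfrac12A\partial_\alpha|\eta_+|^2.$$
Thus $\operatorname{Im}(\bar\eta_+\partial_t\eta_+)\in\mathcal O$. Also $\tau\partial_t\eta_+=\partial_t(\tau\eta_+)-\tau_t\eta_+$. Consequently
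$$\dot Fw=\frac{4\bar\eta_+\partial_t\eta_+}{|z_\alpha|^2}+2i\tau\partial_t\eta_+\in\partial_t\mathfrak q+\mathcal O+\partial_t(T_n\mathcal O),\qquad\mathfrak q=\frac{2|\eta_+|^2}{|z_\alpha|^2}.\tag{9.6}$$

Next we treat $A_1\eta$, using (9.5). We have $A\tau_\alpha\eta_+=(A\tau\eta_+)_\alpha-\tau(A\eta_+)_\alpha$. By (7.1), the last term is a combination of $\tau\partial_t\eta_+$ and
$$\tau\partial_t^2\eta_+=\partial_t^2(\tau\eta_+)-\partial_t(\tau_t\eta_+)-\tau_t\partial_t\eta_+.$$
It follows that
$$A_1\eta\in\mathcal O+\partial_t\mathcal O+\partial_t^2(T_n\mathcal O).\tag{9.7}$$

*Step 4: the second variation.* The system (2.6) holds for the $\mu$-derivative of the family, up to $O(\mu^2)$. Differentiate it once more at $\mu=0$. Let
$$\eta_2=\operatorname{Im}(\bar w_2z_\alpha)+\operatorname{Im}(\bar ww_\alpha)$$
be the derivative of $\eta$, and let $R$ be the derivative of $2g$ at fixed $\alpha$. Then $R-\dot Fw$ is the boundary value of a holomorphic function, and
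$$\partial_t\eta_2=\partial_\alpha\operatorname{Im}R,\qquad\partial_\alpha\big(\operatorname{Re}R_t+2\operatorname{Im}R+A\eta_2+A_1\eta\big)=0.$$
Set $\Psi=\int_{t_1}^t\operatorname{Re}R$. Integrate the first equation once and the second twice, using (9.6) and (9.7). This gives
$$\eta_2=\partial_\alpha\mathcal H(\Psi-\mathfrak q)-\int(\partial_\alpha\mathcal H)_t(\Psi-\mathfrak q)\,dt+T_n\mathcal O,$$
$$\Psi_\alpha=-2\int\eta_2\,dt-\partial_\alpha\iint A\eta_2\,dt\,dt+T_n\mathcal O.$$
Here $\partial_\alpha\mathcal H\Psi$ depends only on $\Psi_\alpha$.

Let $\mathsf n_j=\int(\|\eta_2\|_{-j}+\|\Psi_\alpha\|_{-j})\,dt$. Substituting the second identity into the first, we get
$$\mathsf n_{j+C}\lesssim k^C(I+T_n\mathsf n_j).$$
Now $\mathsf n_0$ is polynomially bounded in $m$, and $T_nk^C\le\ell m^{-1/5}$. After a number of iterations depending on $N$, we obtain $\mathsf n_j\lesssim k^CI$. Inserting this once more gives, for large $j$,
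$$\int_{t_1}^{T_n}\|\eta_2+\partial_\alpha\mathcal H\mathfrak q\|_{-j}\,dt\lesssim T_nk^CI.\tag{9.8}$$

*Step 5: pointwise bounds near $\alpha_n$.* Suppose that $\mathsf f$ is holomorphic and polynomially bounded within distance $c\varepsilon_{n-1}$ of $\alpha_n$. Then, for any prescribed $j'$,
$$|\partial^i\mathsf f(\alpha)|\lesssim k^{i+1}\|\mathsf f\|_{-j}+m^{-j'}\qquad\text{for }|\alpha-\alpha_n|\le1/k,\ i\le2.$$
To see this, test $\mathsf f$ against a bump of width $1/k$ at $\alpha_n$ whose moments reproduce $\partial^i\mathsf f(\alpha)$ on polynomials of high degree. The Taylor remainder gains the factor $(k\varepsilon_{n-1})^{-1}=m^{-10/M}$ for each degree.

By Step 1 this applies to the function in (9.8). Off the diagonal, the kernel of $\partial_\alpha\mathcal H$ is
$$-\frac{\theta_\alpha(\alpha)\,\theta_\alpha(\alpha')}{4\pi\sin^2\frac12(\theta(\alpha)-\theta(\alpha'))}.$$
For $\alpha\in\Delta_{20}$ and $\alpha'$ in the support of $\mathfrak q$, it equals $-(1+O(T_n))/(4\pi)$. Its $\alpha$-derivatives are bounded there.

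Near $\alpha_n$ write $w_2=z_\alpha(\tau_2-i\nu)$, so that $\nu=\eta_2/|z_\alpha|^2$. By (9.3) and (9.8),
$$\int\sup_{\Delta_{20}}\big|\nu-2c_*|\kappa'|^2m'^{-1/2}\tilde y^2\big|dt\lesssim T_nk^CI,\qquad\int\sup_{\Delta_{20}}\sum_{i\le2}|\partial_\alpha^i\nu|\,dt\lesssim k^CI.$$
The tangential and normal parts of the second variation of (2.2) are, near $\alpha_n$,
$$\partial_t^2\tau_2=-A\nu_\alpha+\operatorname{lin}(\partial_t\tau_2,\nu_t,\tau_2,\nu),\qquad A_2=\nu_{tt}-A\partial_\alpha\tau_2+\operatorname{lin}(\partial_t\tau_2,\nu_t,\tau_2,\nu).$$
The data at $t_1$ vanish. The first equation bounds $\tau_2$ and $\partial_\alpha\tau_2$ in $L^1_t$ by a multiple of $T_nk^CI$. The second then shows that $\iint A_2-\nu$ obeys the same bound.

Finally, $A_Y-A_U-A_1-\frac12A_2$ is of size $\preceq W'^3$ on $\Delta_{20}$. This proves (9.2). ∎

## 10. The response of a switch

**Proposition 10.1.** *Let $q\in\mathcal Q_{n+1}(\vartheta)$. There are $\hat q\in\mathcal Q_n(\vartheta)$ and a solution $X$ on $[s_{n+1},s_n]$ with $X(s_{n+1})=U_n(s_{n+1})+q$, such that, on the contour $h_{n+1}$ with floor $\varepsilon_{n+1}$,*
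$$\|X-U_n\|\preceq m^{-N},\qquad e^{\Gamma_n(s_n)/2}\,\|X(s_n)-U_{n-1}(s_n)-\hat q\|\preceq m^{-22N}.\tag{10.1}$$

*Proof.* Let $t_1$, $Y$, $\Theta$ and $I$ be as in section 9. Let $f_Y$ solve (7.2) with the coefficient $A_Y$ and the data of $f_P$ at $t_1$.

*Step 1: the amplitude.* The difference $r=f_Y-f_P$ has zero data and source $-\mathcal K_{\Theta_{tt}}f_P$. The frozen equation has the Green function
$$\mathcal G(t,t')=\big(y_+(t)y_-(t')-y_-(t)y_+(t')\big)/\mathsf w.$$
After two integrations by parts, the frozen solution with this source is
$$r^0(t)=-\mathcal K_{\Theta(t)}f_P(t)-\int_{t_1}^t\mathcal K_{\Theta(t')}\,\partial_{t'}^2\big(\mathcal G(t,t')f_P(t')\big)\,dt'.\tag{10.2}$$
Put $B=m^{5/4}bI$. By (6.1), (8.1) and (8.2),
$$\kappa_n=-b\,\mathfrak c\,|\kappa'|^2,\qquad Be^{\bar G}=\ell^{O(1)}|\kappa_n|.$$

The operator $\mathcal K_\Theta$ has size at most $Cm\sup|\Theta|$, and $\int\sup|\Theta|\,dt\le\ell^CI$ by (9.2). So Lemma 7.1 and (8.3) bound the integral in (10.2) by $\ell^CBe^{G(t)}$. The first term in (10.2) has $L^1_t$ norm at most $\ell^CmbI$. By (9.1), that term and its time derivative are also $\preceq W'be^{-G(t)}$. Lemma 7.2 now gives
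$$|r-r^0|_t\le\ell^Cm^{-1/4}Be^{G(t)}.$$
In particular,
$$|f_Y|+|\partial_tf_Y|\preceq be^{-G(t)}+We^{G(t)-\bar G}.\tag{10.3}$$

At $t=s_n$ we have $e^{-2G(t)}\le m^{-39MN}$. So the first term in (10.2), the part of $\mathcal G$ containing $y_-(t)$, and $f_P$ itself are all smaller than $m^{-1}Be^{G(t)}$, together with their time derivatives. In the remaining part, (8.3) and (7.2) give
$$\mathcal K_\Theta\,\partial_t^2(y_-f_P)=mb\,\Theta\,(y_-^2)''+O\big(\ell^Cm^{5/4}b\sup|\Theta|\big).$$
Insert (9.2). The intervals $[0,t_1]$ and $[s_n,t_n]$ contribute less than a fraction $m^{-1}$ of the integral in (8.1). We conclude that, on $\Delta_{10}$,
$$|f_Y-\kappa_ny_+|_{s_n}\le\ell^Cm^{-1/6}Be^{G(s_n)}\le m^{-1/10}|\kappa_n|m^{-40N}.$$
Thus $\hat q=\pi_U[f_Y](s_n)$ belongs to $\mathcal Q_n(\vartheta)$.

*Step 2: the approximate solution.* Put
$$\varpi=\pi_Y[f_Y]-\pi_P,\qquad\xi=U_n-U=\pi_P+e_n,\qquad\tilde X=Y+\xi+\varpi.$$
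At $t_1$ the amplitudes and the labels agree, and $q$ is negligible near $\alpha_n$. Hence $\tilde X(t_1)=U_n(t_1)+q$ up to a negligible error.

By (7.5) and (10.3),
$$\|\varpi\|+\|\pi_P\|\preceq\big(be^{-G(t)}+We^{G(t)-\bar G}\big)e^{\Gamma_n/2}.\tag{10.4}$$
For $t\le T_{n+1}$ we have $G(t)\le1$. There (9.1) and Duhamel's formula, without integration by parts, give the better bound
$$\|\varpi\|\preceq W'e^{-\Gamma'/2}\,be^{\Gamma_n/2}.\tag{10.5}$$

By Lemma 7.3, up to a negligible error,
$$-\mathcal E(\tilde X)=\big[\mathcal F(Y+\xi+\varpi)-\mathcal F(Y+\xi)-\mathcal F'(Y)\varpi\big]+\big[\mathsf H(Y)-\mathsf H(U)\big],$$
where $\mathsf H(X)=\mathcal F(X+\xi)-\mathcal F(X)-\mathcal F'(X)\pi_P$. Therefore
$$\|\mathcal E(\tilde X)\|\preceq\|\varpi\|\big(\|\varpi\|+\|\xi\|\big)+\|Y-U\|\big(\|e_n\|+\|\xi\|^2\big).$$

For the contour $h_{n+1}$ we take $L=(\Gamma_n+\Gamma')/2+O(1)$. The factor $e^{\Gamma'/2}$ equals $1$ after $T_{n+1}$. Before that time it is absorbed by (9.1) and (10.5). Using (7.3), (8.4) and (10.4), we obtain for $t\le s_n$
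$$e^L\|\mathcal E(\tilde X)\|\preceq b^2e^{3\bar G/2}+m^{-5MN}+W^2e^{-(\bar G-G(t))/2}\preceq m^{-22N}.$$
Proposition 4.1 gives $X$ with $e^L\|X-\tilde X\|\preceq m^{-22N}$. The first bound in (10.1) follows from (9.1) and (10.4).

At $s_n$ we have
$$\tilde X-U-\hat q=(Y-U)+e_n+\big(\pi_Y[f_Y]-\pi_U[f_Y]\big).$$
The first and last terms are $\preceq W'\le m^{-MN}$, while $e^{\Gamma_n(s_n)/2}\preceq m^{20N}$. Together with (8.4), this gives the second bound. ∎

## 11. The proof of Theorem 2.1

By (6.4), Cauchy's estimates and $N_n\to\infty$, the $U_n$ converge in $C^\infty$ to a solution $U_\infty$ on $[-T,T]$.

**Lemma 11.1.** *For every $n$ and $q\in\mathcal Q_n(\vartheta)$ there is a solution $X_n[q]$ on $[s_n,T]$ with datum $U_{n-1}(s_n)+q$. It is holomorphic for the contour $h_n$ and floor $\varepsilon_n$. If $q\in\mathcal Q_{n+1}(\vartheta)$, then $X_{n+1}[q]$ is the solution of Proposition 10.1 on $[s_{n+1},s_n]$, and*
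$$\|X_{n+1}[q]-X_n[\hat q]\|\le m_n^{-10N_n}\quad\text{on }[s_n,T],\text{ with floor }\varepsilon_{n+1}.\tag{11.1}$$

*Proof.* For $n=1$, apply Proposition 4.1 to $\tilde X=X^0$, using (7.6). The difference from $X^0$ is $\preceq W_1$.

For the inductive step, use Proposition 10.1 up to time $s_n$. After $s_n$, apply Proposition 4.1 to $\tilde X=X_n[\hat q]$. On $[s_n,T]$ the contours $h_n$ and $h_{n+1}$ coincide, and by (8.5),
$$L(s_n)\le\tfrac12\Gamma_n(s_n)+11N_n\ell_n.$$
So (10.1) bounds the weighted size of the datum by $\preceq m_n^{-11N_n}$. This gives (11.1).

It remains to check that Lemma 6.1 applies to the solutions so obtained. By (6.4), (10.1), (11.1) and Cauchy's estimates, for $j>n$ and every $d$,
$$\|X_j[q]-U_\infty\|_{C^d}\le C_d\sum_{i\ge n}m_i^{10Md-N_i/2}\quad\text{on }[s_{n+1},s_n].\tag{11.2}$$
On $[s_1,T]$ the same bound holds with $n=1$. For $d\le10$ it holds on the contours as well. Since $\rho\ge s_{n+1}\ge m_n^{-M/4}$ on $[s_{n+1},s_n]$ and $N_1\gg M$, the condition (6.3) is preserved. ∎

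Fix $\vartheta$. For each $j$ choose $q_j^{(j)}\in\mathcal Q_j(\vartheta)$, for instance the one with $f=\kappa_jy_+$. Repeated use of Proposition 10.1 produces $q_n^{(j)}\in\mathcal Q_n(\vartheta)$ for all $n<j$.

The series in (11.2) converges for every $d$, because $N_i\to\infty$. So a subsequence of $X_j[q_j^{(j)}]$ converges, locally uniformly on $(0,T]$ with all derivatives, to a solution $X^\vartheta$. By (11.2), $X^\vartheta-U_\infty\to0$ in every $C^d$ norm as $t\downarrow0$.

Define $X^\vartheta=U_\infty$ for $t\le0$. Then $X^\vartheta$ is continuous on $[-T,T]$ with values in $C^\infty$, and it solves (2.3) in integrated form. It is therefore smooth in time as well. It is close to $X^0$, so its boundary is embedded and $A>0$ at $t=\pm T$.

It remains to distinguish the solutions. By (7.3), $e^{\Gamma_n(s_n)/2}\ge m^{20N}$. Hence (10.1) and (11.1) give, for $j>n$,
$$\big\|X_j[q_j^{(j)}](s_n)-U_{n-1}(s_n)-q_n^{(j)}\big\|\preceq m^{-42N}.$$
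On the other hand, $|\kappa_n|y_+(s_n)\ge\ell^{-C}m^{-41N}$. Evaluate at $\lambda=\theta(s_n,\alpha_n)$, with the labels of $U_{n-1}$, and let $j\to\infty$. By (7.4) and Definition 7.4,
$$\big|Z^\vartheta-Z_{U_{n-1}}\big|(s_n,\lambda)=\frac{2W_n\,y_+(s_n)}{|z_\alpha(s_n,\alpha_n)|}\,e^{2^{-n}\vartheta}\big(1+O(m_n^{-1/11})\big).$$
The first factor on the right does not depend on $\vartheta$, and $2^nm_n^{-1/11}\to0$. So if $\vartheta\ne\vartheta'$, then $Z^\vartheta(s_n)\ne Z^{\vartheta'}(s_n)$ for all large $n$.

This proves Theorem 2.1. Since a domain determines its normalized conformal map, Theorem 1.1 follows. ∎
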